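\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate]{label=(\roman*),itemsep=1pt}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\bG}{\mathbb G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cV}{\mathcal V}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cC}{\mathcal C}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ii}{\mathrm i}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\lessapprox}
\newcommand{\tl}{\tilde\ell}
\newcommand{\norm}[1]{\lVert#1\rVert}
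\newcommand{\ip}[2]{\langle#1,#2\rangle}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sym}{Sym}

\title{Random matrix statistics in the semilocalized phase\\ of the Erd\H{o}s--R\'enyi graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the adjacency matrix of the Erd\H{o}s--R\'enyi graph $\bG(N,d/N)$ with $d=b\log N$ outside the bulk of its spectrum. There the density of states at energy $E$ is $N^{\rho(E)+o(1)}$ with $\rho(E)<1$, and every eigenvector is concentrated on a vanishing fraction of the vertices. We prove that the eigenvalue gaps nevertheless have the statistics of the Gaussian Orthogonal Ensemble (GOE) wherever $\rho(E)>1/2$. This confirms a prediction of Tarzia in the whole range for which it was made.

The proof finds a GOE matrix hidden in the graph. We single out a sparse random set of potential edges and reveal those with a large influence on the spectrum near $E$. The others are shown to contribute an independent GOE summand to a Schur complement. The nondegeneracy of this summand comes from a quantitative unique continuation principle. Neither a local law for the graph nor moment matching is needed.
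\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

In a disordered quantum system, localized eigenvectors are expected to come with Poisson eigenvalue statistics, and eigenvectors that fill the system with random matrix statistics. A third possibility has been much discussed in physics. In a \emph{non-ergodic} phase each eigenvector occupies a vanishing fraction of the system, and yet neighbouring eigenvalues repel as in a random matrix. In this paper we establish this behaviour for the Erd\H{o}s--R\'enyi graph.

Let $A$ be the adjacency matrix of $\bG=\bG(N,d/N)$, where $d=b\log N$ and $b>0$ is fixed, and let $H=A/\sqrt d$. The phase diagram of $H$ was uncovered by Alt, Ducatez and Knowles. Eigenvectors with eigenvalue in $(-2,2)$, away from $0$, are completely delocalized \cite{ADK20,ADK22}. If $b<b_*:=1/(2\log2-1)$, then the spectrum extends beyond $[-2,2]$. A vertex of degree $ad$ with $a>2$ creates eigenvalues near $\pm a/\sqrt{a-1}$ \cite{ADK19}, and hence the number of eigenvalues near $E>2$ is $N^{\rho(E)+o(1)}$ as long as
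\begin{equation}\label{rho}
\rho(E):=1-b\,(a\log a-a+1),\qquad a=\tfrac12E\bigl(E+\sqrt{E^2-4}\bigr),
\end{equation}
is positive. The corresponding eigenvectors live in small neighbourhoods of the vertices of degree about $ad$ \cite{ADK20}. This part of the spectrum is called the \emph{semilocalized phase}.

Only the outer end of this phase has been understood. At the extreme edge the eigenvalues are Poisson and the eigenvectors are localized around single vertices \cite{ADK21}. Localization was extended to the range $\rho(E)<1/24$ in \cite{ADK24}. Two typical vertices of large degree are coupled with amplitude $N^{-1/2+o(1)}$, while the eigenvalue spacing is $N^{-\rho(E)+o(1)}$. One therefore expects a transition at $\rho(E)=1/2$; see \cite{Tar} and \cite[Appendix G]{ADK24}. On the basis of cavity calculations and numerics, Tarzia \cite{Tar} predicted that for $\rho(E)>1/2$ the eigenvalues have Wigner--Dyson statistics on the scale of their spacing.

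We prove this prediction for all $b$ and all energies with $\rho(E)>1/2$. To our knowledge, this is the first proof of random matrix statistics in a non-ergodic phase of a model that has no built-in mean-field component.

The usual route to universality \cite{ESY} starts from a local law and then compares the matrix with one that has a Gaussian component. Neither step is available here. The diagonal entries of the Green function do not concentrate at the vertices that carry the spectrum, no deterministic approximation of the density of states is known on small scales, and the entries of $H$ are far from Gaussian. We show instead that, after a suitable conditioning, the part of $H$ responsible for the eigenvalues near $E$ \emph{already has} a Gaussian component.

We end with a review of related work. GOE statistics in the bulk of Erd\H{o}s--R\'enyi graphs were proved for polynomially large $d$ in \cite{EKYY,HLY}, and recently for $d\gg(\log N)^2$ by Henheik and Knowles \cite{HK}. For random regular graphs of fixed degree they were obtained in \cite{HHW,OAI}. All these results concern completely delocalized phases. Non-ergodic phases are known for the Rosenzweig--Porter model and its relatives \cite{VW,Ben,CEH}, where a mean-field matrix is part of the definition.

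Our argument borrows several ideas. Resampling edges goes back in this context to \cite{BKY}; see also \cite{HK}. Our unique continuation estimate is akin to the no-gaps delocalization of \cite{RV}, and its proof is a peeling argument as for expander codes \cite{SS}. We also use the small-ball method of \cite{KM} and Stein's method in the form of \cite{Cha}. The final input is the universality of Dyson Brownian motion \cite{LSY}.

\paragraph{Conventions.}
Quantities depend on $N$ unless they are called fixed or constant. We write $X\lesssim Y$ if $X\le CY$ for a constant $C$. An event holds \emph{with high probability} if its probability tends to $1$. It holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O(N^{-C})$ for every constant $C$.

\subsection{Results}

Let $\lambda_1\ge\dots\ge\lambda_N$ be the eigenvalues of $H$, and let $\cN(I)$ be the number of them in $I$. Choose any integer sequence $m\to\infty$ with $m=N^{o(1)}$. The gaps and the local mean spacing are
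\[
s_i:=\lambda_i-\lambda_{i+1},\qquad \bar s_i:=\frac{\lambda_{i-m}-\lambda_{i+m}}{2m}.
\]
Let $\mathrm{Sine}_1$ be the bulk limit of the GOE, with unit intensity. Let $\varsigma_1,\varsigma_2,\dots$ be its consecutive gaps, seen from a typical point (that is, under the Palm measure).

\begin{theorem}[GOE statistics in the semilocalized phase]\label{thm}
Fix $b>0$ and an interval $I=[E_0,E_1]$ with $2<E_0<E_1$ and $\rho(E_0)>1/2$. Then for every fixed $p$ and every bounded continuous $F\colon\R^p\to\R$,
\begin{equation}\label{main}
\frac1{\cN(I)}\sum_{i:\,\lambda_i\in I}F\Bigl(\frac{s_i}{\bar s_i},\dots,\frac{s_{i+p-1}}{\bar s_i}\Bigr)\longrightarrow\E F(\varsigma_1,\dots,\varsigma_p)
\end{equation}
in probability as $N\to\infty$.
\end{theorem}

Terms with $\bar s_i=0$ may be defined as $0$. In particular, the spacing distribution converges to the Gaudin--Mehta law, and the distribution of the ratios $s_{i+1}/s_i$ converges to that of the GOE.

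\begin{remark}[Range of parameters]
Since $\rho(2+)=1-b/b_*$, such intervals exist exactly when $b<b_*/2\approx1.29$. This includes all $b<1$, where the graph is disconnected.
\end{remark}

\begin{remark}[Non-ergodicity]
By \cite{ADK20}, every eigenvector with eigenvalue in $I$ has all but $o(1)$ of its mass on $N^{\rho(E_0)+o(1)}\ll N$ vertices. Thus GOE statistics hold on both sides of the transition at $E=2$, if one grants them in the bulk, and the loss of ergodicity at $2$ is not detected by the gaps.
\end{remark}

\begin{remark}[Scope]
The theorem describes the gaps of a single large graph, averaged over $I$ and unfolded by the empirical spacing. We do not prove a fixed-energy statement. The threshold $1/2$ is the one conjectured to be optimal, but we do not treat the regime $\rho\le1/2$.
\end{remark}

\paragraph{Structure of the paper.}
In Section \ref{sec:main} we state three core propositions, deduce Theorem \ref{thm} from them, and sketch their proofs. Section \ref{sec:pre} contains properties of the graph. The propositions are proved in Section \ref{sec:wegner}, Sections \ref{sec:sites}--\ref{sec:gauss}, and Section \ref{sec:goe}, respectively. Quoted tools are stated in Appendix \ref{sec:tools}.

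\section{Proof of the main result}\label{sec:main}

\subsection{Basic notations}

We fix $b,I,m,p,F$, and we may assume that $F$ is Lipschitz. We write $F_i$ for the summand in \eqref{main} and $\bar F$ for the limit. Set $\rho:=\rho(E_0)$ and
\[
\kappa:=\frac{E_0-2}4,\quad \omega:=\frac1{10}\min\Bigl\{\frac b{b_*},\rho-\frac12\Bigr\},\quad\gamma:=\frac\omega{1000},\quad\alpha:=\frac\gamma{100},\quad D_1:=N^\gamma,\quad D_2:=D_1^{40}.
\]
The constant $\delta>0$ is chosen small enough in terms of $\alpha$. We write $X\la Y$ if $X\le N^{C\delta}Y$ for an absolute constant $C$.

Let $\cN_E(r):=\cN([E-r,E+r])$, $G(z):=(H-z)^{-1}$ and $|G|:=|H-z|^{-1}$. We denote the operator norm by $\norm\cdot$ and the Hilbert--Schmidt norm by $\norm\cdot_2$. For a vertex set $S$, we write $1_S$ for the coordinate projection and $\one_S$ for the indicator vector. A GOE matrix of size $D$ has off-diagonal variance $1/D$. Two decreasing sequences are \emph{$\epsilon$-close} on an interval if, after a shift of labels, corresponding terms differ by at most $\epsilon$ whenever one of them lies in the interval.

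For fixed $E>2$ with $\rho(E)>0$ we have $\cN([E,\sqrt d/2])=N^{\rho(E)+o(1)}$ with high probability; see \cite[Theorem 1.7]{ADK20} and \cite[Appendix B]{ADK24}. Changing the edges at one vertex changes the number of eigenvalues in an interval by $O(1)$. By McDiarmid's inequality this number is w.o.p.\ within $\sqrt N\log N$ of its mean. Let $I_+$ be the $10N^{-\omega/2}$-neighbourhood of $I$. As $\rho>1/2$ and the function \eqref{rho} is continuous and strictly decreasing, we obtain w.o.p.
\begin{equation}\label{count}
\cN(I)=(1+o(1))\,\E\cN(I)=N^{\rho+o(1)},\qquad \cN(I_+)=(1+o(1))\,\E\cN(I_+)=N^{\rho+o(1)}.
\end{equation}

\subsection{GOE statistics -- proof of Theorem \ref{thm}}

The first core proposition is a weak Wegner estimate, valid down to very small scales.

\begin{proposition}[Wegner estimate]\label{p:wegner}
With high probability, $\cN_E(r)\lesssim N^{1-3\omega}r+N^\delta$ for all $E\in I$ and $0<r\le\kappa$.
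\end{proposition}

Let $\Omega$ be the intersection of the events of Proposition \ref{p:wegner} and Lemma \ref{l:graph} below. Since the local density of eigenvalues is not known in advance, we try a bounded number of values $n$ for it.

\begin{definition}[Windows]
Let $\ell$ be an integer power of $2^{\lceil\delta\log_2N\rceil}$ such that $n:=N^{\alpha/4}/\ell$ lies in $[N^{1/2+\omega},N^{1-\omega}]$. A \emph{window} is an interval $W=[j\ell,(j+1)\ell)\subset I$ with $j\in\mathbb Z$. We denote its centre by $E$ and set
\[
\eta_j:=D_j/n,\qquad z_j:=E+\ii\eta_j\qquad(j=1,2),\qquad\tl:=\ell/\eta_1=N^{\alpha/4}/D_1.
\]
The window is \emph{admissible} if $\Omega$ holds and
\begin{equation}\label{adm}
\cN_E(r)\le N^{2\delta}nr\ \text{ for }\eta_1\le r\le N^{-\omega/2},\qquad\cN_E(\eta_1)\ge N^{-3\delta}D_1,\qquad\cN_E(2\ell)\ge N^{\alpha/4-3\delta}.
\end{equation}
\end{definition}

There are $O(1)$ lengths $\ell$, and any two windows are nested or disjoint. All estimates below are uniform in the window. The next proposition is the heart of the paper. We abbreviate $\epsilon_*:=N^{-2\alpha/3}/D_1$.

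\begin{proposition}[Gaussian component]\label{p:gauss}
For each window $W$ there are, on an extension of the probability space, a $\sigma$-algebra $\cF$ and an event $\Xi\in\cF$ with the following properties.
\begin{enumerate}
\item $\E\bigl[\cN(W)\,1_{W\text{ admissible}}\,1_{\Xi^c}\bigr]\le o(1)\,\E\cN(W)+N^{-5}$.
\item On $\Xi$ and conditionally on $\cF$, there are deterministic $D\in[N^{-3\delta}D_1,N^{2\delta}D_1]$ and $t=N^{-\alpha+O(\delta)}$, a random symmetric $D\times D$ matrix $V$, and a GOE matrix $\Gamma$ independent of $V$, such that the following holds with probability $1-O(D_1^{-3})$. We have $\norm V\lesssim1$ and $\cN_E(2\eta_1)\ge1$, and the spectra of $(H-E)/\eta_1$ and $V+\sqrt t\,\Gamma$ are $\epsilon_*$-close on $[-3\tl,3\tl]$.
\end{enumerate}
\end{proposition}

The third proposition treats the resulting Gaussian model, with no regularity assumption on $V$.

\begin{proposition}[Deformed GOE]\label{p:goe}
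Let $D,t,\Gamma$ be as above and let $V$ be deterministic with $\norm V\lesssim1$. Consider all sequences that are $\epsilon_*$-close on $[-3\tl,3\tl]$ to the spectrum of $V+\sqrt t\,\Gamma$. Depending on $V$, one of the following holds, with errors uniform in $V$.
\begin{enumerate}[label=(\alph*)]
\item W.o.p., every such sequence has fewer than $N^{\alpha/4-3\delta}$ points in $[-2\tl,2\tl]$.
\item There is a deterministic $\Lambda\le D$ such that w.o.p.\ every such sequence has $(1+o(1))\Lambda$ points in $[-\tl/2,\tl/2)$. With high probability, the average of $F_i$ over these points is $\bar F+o(1)$ for every such sequence.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm}]
We first show that, on $\Omega$ and \eqref{count}, all but $o(\cN(I))$ eigenvalues in $I$ lie in an admissible window. Let $r_0:=N^{-\omega/2}$. Call an eigenvalue $\lambda\in I$ \emph{typical} if
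\begin{equation}\label{typ}
\cN_\lambda(r_0)\ge N^{\rho-\delta}r_0,\qquad\frac{\cN_\lambda(r)}r\le N^\delta\,\frac{\cN_\lambda(r')}{r'}\quad\text{for all dyadic }N^{-2}\le r'<r\le4r_0.
\end{equation}
Cutting $I$ into intervals of length $r_0$ shows that the first condition fails for $O(N^{\rho-\delta})$ eigenvalues. For the second, cut $\R$ into blocks of length $r$, and each block into cells of length $r'$. If the condition fails for $\lambda$, then its cell contains at most $N^{-\delta}r'/r$ times as many eigenvalues as its block and the two adjacent blocks together. Summing over cells gives at most $3N^{-\delta}\cN(I_+)$ failures for each pair $r,r'$. So $o(\cN(I))$ eigenvalues are atypical.

Let $\lambda$ be typical. Among all integer powers $\ell$ of $2^{\lceil\delta\log_2N\rceil}$, choose the largest for which $\cN_\lambda(\eta_1)\le D_1$; it exists by Proposition \ref{p:wegner}. Then $\cN_\lambda(2N^\delta\eta_1)>D_1$. This and Proposition \ref{p:wegner} give $n\le N^{1-\omega}$, while \eqref{typ} gives $n\gtrsim N^{\rho-2\delta}\ge N^{1/2+\omega}$. Moreover, \eqref{typ} yields
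\[
\cN_\lambda(r)\lesssim N^\delta nr\quad(\eta_1\le r\le2r_0),\qquad\cN_\lambda(r)\gtrsim N^{-2\delta}nr\quad(\ell\le r\le\eta_1).
\]
Hence the window of length $\ell$ containing $\lambda$ is admissible. The only exceptions are the $O(D_1)$ typical eigenvalues that lie within their own $\ell$ of an endpoint of $I$.

Now fix $\epsilon>0$. Call a nonempty window \emph{good} if the average of $F_i$ over it is within $\epsilon$ of $\bar F$, and \emph{bad} otherwise. On $\Xi$, condition on $\cF$ and $V$ and apply Proposition \ref{p:goe}. Put $\Lambda=0$ unless $\norm V\lesssim1$ and case (b) holds. In case (a) the last condition in \eqref{adm} fails. Since $\cN(W)\le N^{2\delta}D_1$ for admissible $W$, we obtain on $\Xi$
\begin{align*}
\E\bigl[\cN(W)\,1_{W\text{ admissible and bad}}\,\big|\,\cF\bigr]&\le o(1)\,\E[\Lambda|\cF]+O(N^{2\delta}D_1^{-2}),\\
\E[\Lambda|\cF]&\le2\,\E[\cN(W)|\cF]+O(N^{2\delta}D_1^{-2}).
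\end{align*}
We also have $\P(\Xi)\le2\P(\cN_E(2\eta_1)\ge1)$. The sum of these probabilities over all windows is $O(D_1\E\cN(I_+))$, because $\eta_1/\ell\le D_1$. Together with Proposition \ref{p:gauss}(i) and \eqref{count}, this shows that the expected number of eigenvalues in admissible bad windows is $o(\E\cN(I))$.

Thus, with high probability, all but $o(\cN(I))$ eigenvalues in $I$ lie in good windows. The maximal good windows are disjoint. So the left-hand side of \eqref{main} is within $\epsilon+o(1)$ of $\bar F$.
\end{proof}

\subsection{Sketch of the proof}

We explain Proposition \ref{p:gauss}. Choose about $k$ random pairs of vertices, called \emph{sites}, and let a fair coin decide whether each site is an edge. An eigenvector has entries of size about $N^{-1/2}$ at typical vertices. One coin therefore changes the matrix of $H$, in the basis of eigenvectors near $E$, by about $1/N$ per entry, and $k$ coins change it by $\sqrt k/N$. This exceeds the spacing $1/n$ when $k\gg N^2/n^2$. On the other hand, the sites act almost independently only if $k\ll N$. The two conditions are compatible precisely when $n\gg N^{1/2}$, which is the origin of the threshold.

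There are three obstacles. First, some sites lie close to vertices of large degree and have a large effect. Which sites do so depends on the other coins. In Section \ref{sec:sites} we lower $\im z$ in tiny steps and reveal such sites as they appear. Talagrand's inequality shows that this does not set off a cascade.

Second, the remaining coins must move the matrix in \emph{every} direction, although most of the mass of the eigenvectors is out of their reach. Unique continuation (Lemma \ref{l:uc}) shows that deleting a small set of vertices always leaves a fraction $N^{-o(1)}$ of the mass. This is enough.

Third, the Schur complement $M$ on the $D_1$ eigenvectors nearest to $E$ is not linear in the coins. However, its discrete derivatives factor through a fixed space of dimension about $D_2\gg D_1$, on which they have an explicit one-sided inverse. An integration by parts then splits a GOE matrix off $M$.

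\section{Preliminaries}\label{sec:pre}

\subsection{Properties of the graph}

Let $\cL$ be the set of vertices of degree at most $d/10$.

\begin{lemma}\label{l:graph}
With high probability the following holds.
\begin{enumerate}
\item $\norm{H-\E H}\lesssim1$, and all degrees are $O(d)$.
\item Every set of $j\le N/d^4$ vertices spans at most $3j/2$ edges.
\item $|\cL|=o(N)$. For a constant $K$, each component of $\bG|_{\cL}$ has at most $K$ vertices, and each vertex has at most $K$ neighbours in $\cL$.
\item There is a set $\cV$ of at most $N^{1-9\omega}$ vertices, each of degree at least $2d$, such that the restriction of $H$ to $\cV^c$ has only one eigenvalue above $2+\kappa$. This eigenvalue is $(1+o(1))\sqrt d$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i) see \cite[Proposition 3.1 and Section 5.4]{ADK24}. The probability that (ii) fails is at most $\sum_{j\le N/d^4}(eN/j)^j(jd/N)^{3j/2}\le\sum_{j\ge1}(e/\sqrt d)^j$.

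A vertex has at most $d/10$ neighbours outside a given bounded set with probability at most $N^{-b/2}$. So the expected number of subtrees with at most $K+2$ vertices, $K+1$ of which are in $\cL$, is $O(Nd^{K+1}N^{-b(K+1)/2})$. This tends to zero for large $K$, which gives (iii).

For (iv), let $\cV$ consist of the vertices of degree at least $(2+\kappa')d$, for a small constant $\kappa'>0$. Bennett's inequality gives $\E|\cV|\le N^{1-b/b_*}$. The bound on the second eigenvalue is \cite[Proposition 3.4(i)]{ADK24} with $\mu=1$, and the value of the first follows from (i).
\end{proof}

By (i) we have $\norm{1_SH}\lesssim1$ whenever $|S|\le N/d$. By (iv) and interlacing, $H$ has at most $N^{1-9\omega}+1$ eigenvalues above $2+\kappa$.

\subsection{Unique continuation}

\begin{lemma}\label{l:uc}
On the event of Lemma \ref{l:graph}, for all $z$ with $1\le|z|\lesssim1$, all $S$ with $|S|\le N/d^6$, and all $\varphi\in\mathbb C^N$,
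\[
\norm\varphi\le N^{o(1)}\bigl(\norm{1_{S^c}\varphi}+\norm{(H-z)\varphi}\bigr).
\]
\end{lemma}

\begin{proof}
Let $R$ denote the bracket on the right. We find $S'\subset S$ with $|S'|\lesssim|S|/d$ and $\norm{1_{S\setminus S'}\varphi}\lesssim R$. After $O(\log N/\log d)$ repetitions the set is empty, and the accumulated constant is $N^{o(1)}$.

Let $T$ be the set of vertices outside $S$ with at least two neighbours in $S$. Then $|S\cup T|\le N/d^4$. Let $e(S)$ count the edges within $S$ and $e(S,T)$ those between $S$ and $T$. Lemma \ref{l:graph}(ii) gives $e(S)+e(S,T)\le\frac32|S|+\frac34e(S,T)$, so that $2e(S)+e(S,T)\le6|S|$.

Call a neighbour of $v\in S$ \emph{private} if it is not in $S\cup T$. Split $S\setminus\cL$ into the set $S_1$ of vertices with fewer than $d/20$ private neighbours and the rest, $S_2$. Then $|S_1|\le120|S|/d$. If $w$ is a private neighbour of $v$, then
\[
d^{-1/2}\varphi(v)=((H-z)\varphi)(w)+z\varphi(w)-(H1_{S^c}\varphi)(w).
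\]
Summing squares over the at most $N/d$ private neighbours gives $\norm{1_{S_2}\varphi}\lesssim R$.

Let $L_1$ be the union of the components of $\bG|_\cL$ that are adjacent to $S_1$, so that $|L_1|\le K^2|S_1|$. Let $L_2$ be the union of the other components that meet $S$. All neighbours of $L_2$ lie in $L_2\cup S_2\cup S^c$, and $\norm{1_{L_2}H1_{L_2}}\le K/\sqrt d$. Solving the equation for $(H-z)\varphi$ on $L_2$ gives $\norm{1_{L_2}\varphi}\lesssim R$. Take $S':=S_1\cup(L_1\cap S)$.
\end{proof}

\section{Wegner estimate -- proof of Proposition \ref{p:wegner}}\label{sec:wegner}

In this section $z=E+\ii\eta$ is deterministic, with $E\in I$ and $N^{-1+\delta}\le\eta\le1$. Let
\[
y_u:=\im G_{uu},\qquad\bar y:=\frac1N\sum_uy_u,\qquad\pi(\theta):=\frac1N\,|\{u:y_u\ge\theta\}|.
\]
We use the same notation for induced subgraphs, and a superscript $(x)$ when $x$ is removed. We have $G_{uu}-G^{(x)}_{uu}=G_{ux}^2/G_{xx}$ and $\sum_u|G_{ux}|^2=y_x/\eta$. Hence
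\begin{equation}\label{rem}
\text{removing $j$ vertices changes the vector $(G_{uu})_u$ by at most $j/\eta$ in $\ell^1$.}
\end{equation}
Let $S$ be the set of neighbours of $x$, which is independent of $G^{(x)}$. Let $q_u$ be column $u$ of $(\im G^{(x)})^{1/2}$, so that $\norm{q_u}^2=y_u^{(x)}$, and let $q_S:=\sum_{u\in S}q_u$. Schur's formula reads $-1/G_{xx}=z+\ip{\one_S}{G^{(x)}\one_S}/d$. Thus
\begin{equation}\label{qs}
\im(-1/G_{xx})\ge\norm{q_S}^2/d,\qquad\text{and}\qquad\sum_u\ip{q_u}w^2\le\norm w^2/\eta\quad\text{for all real }w.
\end{equation}
The first lemma spreads a lower bound on $y_u$ from a few vertices to most of them.

\begin{lemma}\label{l:amp}
Let $\theta\ge N^{\delta/2}/(N\eta)$ and $\beta\ge d^{-6}$. W.o.p., if $\sum_u|G_{uu}|\le d^2N/2$ and $\pi(\theta)\ge\beta$, then $\pi(\theta d^{-31})\ge1-e^{-d\beta/2}-d^{-9}$.
\end{lemma}

\begin{proof}
Call a graph \emph{rich} if $\sum_u|G_{uu}|\le d^2N$ and $\pi(\theta/2)\ge\beta/2$. We attach a new vertex $x$ to a rich graph by independent edges. Call $u$ large if $\norm{q_u}^2\ge\theta/2$. The set $S$ contains a large vertex with probability at least $1-e^{-d\beta/2}$. If it does and $\norm{q_S}^2\le\theta/8$, then $\norm{q_u+q_{S\setminus\{u\}}}\le\norm{q_u}/2$ for some large $u\in S$. By independence, this has probability at most
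\[
\frac{2d}N\,\E\bigl|\{u\notin S\text{ large}:\norm{q_u+q_S}\le\norm{q_u}/2\}\bigr|\le\frac{16d}{N\eta\theta}.
\]
Here we used \eqref{qs} and the fact that each $u$ counted satisfies $|\ip{q_u}{q_S}|\ge\norm{q_u}\norm{q_S}/2>0$.

Next, Schur's formula and $\sum_{u,v}|G^{(x)}_{uv}|^2\le d^2N/\eta$ give $\E|1/G_{xx}|\lesssim d^2$. So $|G_{xx}|\ge d^{-14}$ with probability $1-O(d^{-12})$. Since $y_x=|G_{xx}|^2\im(-1/G_{xx})$, we get
\begin{equation}\label{onev}
\P(y_x\ge\theta d^{-30})\ge\beta':=1-e^{-d\beta/2}-d^{-10}.
\end{equation}

Now pick distinct uniformly random vertices $u_1,\dots,u_j$, where $j:=\lceil d^{30}\rceil$. Let $\bG_i$ be $\bG$ without $u_1,\dots,u_i$, and let $\xi_i$ be the indicator of $y_{u_i}\ge\theta d^{-30}$ in $\bG_{i-1}$. Let $\mathcal B$ be the event that all $\bG_i$ are rich and $\sum_i\xi_i\le j(\beta'-d^{-10})$. Exposing $\bG_j,\bG_{j-1},\dots$ in turn, \eqref{onev} and Azuma's inequality give $\P(\mathcal B)\le e^{-d^{10}/2}$.

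Suppose that $\bG$ satisfies the hypotheses of the lemma but not its conclusion. By \eqref{rem}, every $\bG_i$ is rich and has $\pi(\theta d^{-30})\le\beta'-d^{-9}/2$. Exposing $u_1,u_2,\dots$ in turn gives $\P(\mathcal B|\bG)\ge1/2$. So such graphs have probability at most $2\P(\mathcal B)$.
\end{proof}

\begin{lemma}\label{l:centre}
Let $\theta\le\theta'$ satisfy $\theta'/(N\eta\theta^2)\le N^{-\delta/2}$. W.o.p., if $\theta\le y_u\le\theta'$ for all but $N/\sqrt d$ vertices $u$, then $y_x\le8d/\theta$ for every vertex $x$ of degree at least $d$.
\end{lemma}

\begin{proof}
Fix $x$ and a large constant $j$. Call $u$ regular if $\theta/2\le\norm{q_u}^2\le2\theta'$. By \eqref{rem} we may condition on a graph without $x$ in which at most $2N/\sqrt d$ vertices are irregular. Given $|S|=s\ge d$, the probability that $S$ has fewer than $j$ regular elements is at most $s^j(3/\sqrt d)^{s-j}$. This is smaller than any power of $N$.

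So choose $j$ regular elements $u_1,\dots,u_j$ of $S$ at random and condition on the other elements. Put $w_i:=q_{u_i}$ and $w_0:=q_S-\sum_{i=1}^jw_i$. Suppose that $\norm{q_S}^2\le\theta/8$. Then $\norm{w_0}^2\lesssim\theta'$. Taking the scalar product of $q_S$ with $w_i$, we see that for each $i\ge1$ there is $i'\ne i$ with $|\ip{w_i}{w_{i'}}|\ge\theta/(4j)$. These pairs contain a forest on $\{0,\dots,j\}$ with at least $j/2$ edges.

Expose a given forest starting from its roots, with $0$ as a root. By \eqref{qs}, each edge has conditional probability $O(\theta'/(N\eta\theta^2))$. Hence $\norm{q_S}^2\le\theta/8$ has probability $O(N^{-j\delta/4})$. As $j$ is arbitrary, the claim follows from $y_x\le1/\im(-1/G_{xx})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:wegner}]
We work on the event of Lemma \ref{l:graph}, with $E$ in a grid of mesh $N^{-2}$ and $\eta$ dyadic. By Lemma \ref{l:graph}(iv), $\norm\varphi\lesssim\norm{1_\cV\varphi}+\norm{(H-z)\varphi}$ for all $\varphi$. Applying this to the columns of $G$ gives
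\begin{equation}\label{ybar}
\bar y\lesssim\eta+\frac1N\sum_{x\in\cV}y_x.
\end{equation}
In particular $\bar y\lesssim\eta$ for $\eta\ge N^{-4\omega}$. We claim that for smaller $\eta$
\[
\bar y\le\theta_*:=N^{-3\omega}+N^\delta/(N\eta).
\]
If not, take the largest $\eta$ for which this fails. Then $\bar y\lesssim1$ at all larger scales, and $\bar y\lesssim\theta_*$ at scale $\eta$ because $\eta\bar y$ increases with $\eta$. Summing over dyadic scales gives $\sum_u|G_{uu}|\le\Tr|G|\lesssim N\log N$.

Let $\theta_0:=\theta_*N^{-\delta/10}$. Suppose that $\pi(\theta_0)<d^{-6}$. Then Lemma \ref{l:uc}, applied to the columns of $G$ with $S=\{u:y_u\ge\theta_0\}$, gives $\bar y\le N^{o(1)}(\theta_0+\eta)\ll\theta_*$, which is false. So $\pi(\theta_0)\ge d^{-6}$. Seven applications of Lemma \ref{l:amp} give $\pi(\theta)\ge1-2d^{-9}$ for $\theta:=\theta_*N^{-\delta/9}$.

By Markov's inequality, Lemma \ref{l:centre} now applies with $\theta':=d\theta_*$. Inserting its conclusion into \eqref{ybar} gives $\bar y\lesssim N^{-4\omega}+N^{-6\omega+\delta}\ll\theta_*$. This contradiction proves the claim.

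Since $\cN_E(\eta)\le2N\eta\bar y$, the proposition follows for $r\le N^{-4\omega}$. For larger $r$ it follows from $\cN_E(\kappa)\le N^{1-9\omega}+1$.
\end{proof}

\section{Resampling}\label{sec:sites}

In this section and the next we fix a window and set
\[
t_1:=N^{-\alpha},\qquad t_2:=t_1D_1/D_2,\qquad\tau:=t_1D_1/n^2,\qquad k:=\tau N^2.
\]
Then $t_j=\tau D_j/\eta_j^2$ and $N^{2\omega}\le k\le N^{1-\omega}$.

\subsection{Sites and tameness}

Declare each pair of vertices a \emph{site} independently with probability $2\tau$, and let $J_0$ be the set of sites. A site $e$ is an edge if $\sigma_e=1$, where the $\sigma_e\in\{0,1\}$ are independent fair coins. Every other pair is an edge with probability $(d/N-\tau)/(1-2\tau)$. The resulting graph is $\bG(N,d/N)$.

Given the graph, the pairs $e$ are sites independently. The probability $p_e$ is $\tau N/d$ for edges and $\tau/(1-d/N)$ for non-edges. In particular,
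\begin{equation}\label{pe}
\sum_{e\ni u}p_e\lesssim\frac kN\Bigl(1+\frac{\deg u}d\Bigr).
\end{equation}

For $e=\{u,v\}$ let $P_e$ be the $N\times2$ matrix whose columns are the basis vectors of $u$ and $v$. Write $X_{ef}:=P_e^*XP_f$ and $P_J:=(P_e)_{e\in J}$. Adding the edge $e$ adds $P_e\Delta P_e^*$ to $H$, where $\Delta:=d^{-1/2}\bigl(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\bigr)$. For $\eta\ge\eta_1$ define
\[
C_0:=2+\frac2\kappa,\qquad\Theta(\eta):=\frac{N^{4\delta}n}{N\min\{\eta,\eta_2\}},\qquad q(\eta)^2:=N^{2\delta}\frac kN\,\Theta(\eta).
\]
With $\Theta_j:=\Theta(\eta_j)$ we have $\Theta_j\la D_j/(N\eta_j^2)$ and $q(\eta_j)^2=N^{6\delta}t_j$. Also $\Theta\ge1$ and $q\le N^{-\alpha/3}$.

\begin{definition}
A site $e$ is \emph{$L$-tame} at $\eta$ if $G=G(E+\ii\eta)$ satisfies
\[
\norm{G_{ee}}_2\le LC_0,\qquad\Bigl(\sum_{f\in J_0\setminus\{e\}}\norm{G_{fe}}_2^2\Bigr)^{1/2}\le Lq(\eta),\qquad\norm{GP_e}_2\le L\,\Theta(\eta)^{1/2}.
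\]
\end{definition}

\begin{lemma}[Most sites are tame]\label{l:most}
Condition on a graph for which $W$ is admissible.
\begin{enumerate}
\item There is a set $\cU$ with $|\cU^c|\lesssim N^{1-\omega/2}$ such that for $u\in\cU$ we have $|G(E+\ii\eta)|_{uu}\le C_0/2$ for all $\eta\ge\eta_1$, and $-\re G_{uu}(z_2)\gtrsim1$.
\item With high probability, all but $kN^{-\delta}$ sites are $1$-tame at every $\eta\in[\eta_1,N]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\psi_i$ be the eigenvectors of $H$. By Proposition \ref{p:wegner}, the average over $u$ of
\[
\sum_{i:\,\lambda_i\ge E-\kappa}\frac{\psi_i(u)^2}{\min\{|\lambda_i-z_1|,1\}}
\]
is $O(N^{-\omega})$. Let $\cU$ be the set where this sum is at most $N^{-\omega/2}$. For $u\in\cU$, the remaining eigenvalues lie in $[-C,E-\kappa]$ and carry weight $1-o(1)$. This gives (i).

By \eqref{adm} and $n/\eta_2\ge N^{1+\omega}$, we have $\Tr|G(E+\ii\eta)|^2\lesssim N^{1-2\delta}\Theta(\eta)$ for $\eta\ge\eta_1$. By \eqref{pe},
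\[
\E\sum_{e\in J_0}\norm{GP_e}_2^2\lesssim\frac kN\Tr|G|^2,\qquad\E\sum_{e\ne f\in J_0}\norm{G_{fe}}_2^2\lesssim\frac{k^2}{N^2}\Tr|G|^2.
\]
The summands are subharmonic in $z$. Their suprema over $\eta\in[\eta',2\eta']$ are therefore bounded by a constant times their averages over the disc of radius $\eta'$ around $E+\frac32\ii\eta'$. On this disc $\Tr|G|^2\lesssim\Tr|G(E+\ii\eta')|^2$. Summing over dyadic $\eta'$, we find that $O(kN^{-2\delta}\log N)$ sites violate the second or third condition, in expectation. The first condition holds if $e\subset\cU$, and the expected number of other sites is $O(kN^{-\omega/2})$. Markov's inequality gives (ii).
\end{proof}

\subsection{Revealing the sites that are not tame}

Fix a grid $N=h_0>h_1>\dots>h_{l_*}=\eta_1$ that contains $\eta_2$, with steps at most $N^{-5}$ and $l_*\lesssim N^6$. Admissibility is not assumed in the rest of this section.

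\begin{lemma}\label{l:reveal}
There are a $\sigma$-algebra $\cF$ and an $\cF$-measurable set $J\subset J_0$ such that the following holds.
\begin{enumerate}
\item Conditionally on $\cF$, the graph is determined by $\sigma=(\sigma_e)_{e\in J}$, and $\sigma$ is uniform on $\{0,1\}^J$.
\item W.o.p., every $e\in J$ is $2$-tame at every $h_l$.
\item With probability $1-O(N^{-12})$, the set $J$ contains all sites that are $1$-tame at every $h_l$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cF_0$ be generated by $J_0$ and the edges outside $J_0$. Recursively, let
\[
J_{l+1}:=\bigl\{e\in J_l:\P(e\text{ is $1$-tame at }h_{l+1}\,|\,\cF_l)\ge N^{-20}\bigr\},
\]
and let $\cF_{l+1}$ be generated by $\cF_l$ and the coins in $J_l\setminus J_{l+1}$. Put $J:=J_{l_*}$ and $\cF:=\cF_{l_*}$. Since $J_{l+1}$ is $\cF_l$-measurable, the coins in $J_l$ are uniform given $\cF_l$, for every $l$. This proves (i), and (iii) is a union bound.

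Call step $l$ \emph{sound} if, given $\cF_l$, all $e\in J_l$ are $2$-tame at $h_l$ with probability at least $1-N^{-21}$. Step $0$ is sound because $\norm G\le1/N$ at $h_0$. We claim that if step $l$ is sound, then all $e\in J_{l+1}$ are $2$-tame at $h_{l+1}$ with conditional probability at least $1-e^{-(\log N)^3}$. By Markov's inequality step $l+1$ is then sound w.o.p., and a union bound over $l$ gives (ii).

To prove the claim, condition on $\cF_l$, fix $e\in J_{l+1}$, and evaluate $G,q,\Theta$ at $h_{l+1}$. A site that is $2$-tame at $h_l$ is $3$-tame at $h_{l+1}$. Let $\mathcal A\subset\{0,1\}^{J_l}$ be the set of configurations for which $e$ is $1$-tame and all of $J_l$ is $3$-tame. It has probability at least $N^{-20}/2$.

Put $s:=(\log N)^2$. By Lemma \ref{l:tal}, for all $\sigma$ outside a set of probability $2N^{20}e^{-s^2/4}$ there is a probability measure $\nu$ on $\mathcal A$ with $\sum_f\nu(\sigma'_f\ne\sigma_f)^2\le s^2$. For $\sigma'\in\mathcal A$ the resolvent identity reads
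\begin{equation}\label{res}
G(\sigma)P_e=G(\sigma')P_e+\sum_{f\in J_l}(\sigma'_f-\sigma_f)\,G(\sigma')P_f\,\Delta\,G_{fe}(\sigma).
\end{equation}
Let $x_1,x_2,x_3$ be the three left-hand sides in the definition of tameness, for $e$ and at $\sigma$. We take the corresponding norms of \eqref{res}, use tameness for the factors at $\sigma'$, and average over $\nu$. By Cauchy--Schwarz, $\sum_{f\ne e}\nu(\sigma_f'\ne\sigma_f)\norm{G_{fe}(\sigma)}_2\le sx_2$. We treat the term $f=e$ separately, and for $x_2$ also the term $f=i$ in the block row $i$. This gives
\begin{align*}
x_1&\le C_0+d^{-1/2}(C_0x_1+qsx_2),\\
x_2&\le q+d^{-1/2}(qx_1+3C_0x_2+3qsx_2),\\
x_3&\le\Theta^{1/2}\bigl(1+d^{-1/2}(x_1+3sx_2)\bigr).
\end{align*}
Since $d\to\infty$ and $qs\to0$, it follows that $e$ is $(1+o(1))$-tame at $\sigma$. A union bound over $e$ proves the claim.
\end{proof}

\subsection{Concentration of the Green function}

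We write $\E_\cF:=\E[\,\cdot\,|\cF]$. A superscript $[e]$ means that $\sigma_e$ is set to $0$, and $\partial_e$ is the difference between the values at $\sigma_e=1$ and $\sigma_e=0$. An event that holds w.o.p.\ still does so after setting a coin in $J$ to $0$, since this at most doubles conditional probabilities. For $e\in J$ define
\[
g_e:=\E_\cF\,G^{[e]}_{ee}(z_2),\qquad S_e:=1+\sigma_eg_e\Delta,\qquad\hat G_e:=S_eP_e^*G(z_2),
\]
and let $\hat G$ be the matrix with block rows $\hat G_e$. The factor $S_e$ compensates for the effect of $\sigma_e$ on its own row, because
\begin{equation}\label{own}
P_e^*G^{[e]}=(1+\sigma_eG^{[e]}_{ee}\Delta)P_e^*G.
\end{equation}

\begin{lemma}\label{l:conc}
W.o.p.\ we have $|J|\le2k$ and, for $j=1,2$ and all $e\in J$,
\begin{gather}
\norm{P_J^*G(z_j)}^2\la\frac k{N\eta_j^2},\qquad\norm{P_J^*G(z_j)P_J}\la\frac k{N\eta_j},\label{samp}\\
\norm{G(z_j)-\E_\cF G(z_j)}\la t_j^{1/2}/\eta_j,\qquad\norm{G^{[e]}_{ee}(z_2)-g_e}\la t_2,\label{conc1}\\
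\norm{\hat G-\E_\cF\hat G}^2\la\frac{t_2k}{N\eta_2^2},\qquad\norm{\hat G_e-\E_\cF\hat G_e}^2\la t_2\Theta_2.\label{conc2}
\end{gather}
\end{lemma}

\begin{proof}
The bound on $|J|$ is Chernoff's inequality. For \eqref{samp}, condition on the graph; w.o.p.\ its degrees are at most $d^2$. Consider the pairs $e$ with $\norm{G_{ee}}_2\le2C_0$ at every $h_l$. W.o.p.\ they include $J$. For these pairs $\norm{|G(z_j)|_{ee}}\lesssim\log N$, since $|G(z_j)|$ is bounded by a constant times the sum of $\im G$ over roughly dyadic scales in $[\eta_j,N]$. Apply Lemma \ref{l:chern} to the matrices $1_{e\in J_0}|G|^{1/2}P_eP_e^*|G|^{1/2}$. By \eqref{pe} we get
\[
\norm{P_J^*|G(z_j)|^{1/2}}^2\la1+\frac k{N\eta_j}.
\]
As $k/(N\eta_j)=t_jN/n\ge1$, this implies \eqref{samp}.

The other bounds follow from Lemma \ref{l:es}. If $f$ is $2$-tame, then $\partial_fG=-GP_fT_fP_f^*G$ for a $2\times2$ matrix $T_f$ with $\norm{T_f}\le1$. So both variances of $G(z_j)$ are at most $C\Theta_j\norm{P_J^*G}^2\la t_j/\eta_j^2$. The variances of $G^{[e]}_{ee}(z_2)$ are at most $\sum_{f\ne e}\norm{G^{[e]}_{fe}}_2^4\la t_2^2$. This gives \eqref{conc1}.

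Next, $\partial_f\hat G=X_fP_f^*G$, where $X_f$ has $2\times2$ blocks $X_{ef}$. For $e\ne f$ we have $X_{ef}=-S_eG_{ef}T_f$. By \eqref{own} and \eqref{conc1}, $\norm{X_{ff}}\la t_2$. Hence $\sum_e\norm{X_{ef}}^2\la t_2$ and $\sum_f\norm{X_{ef}}^2\la t_2$. By \eqref{samp}, the matrix $(X_{ef})_{e,f}$ has norm $\la k/(N\eta_2)$. The two variances of $\hat G$ are therefore
\[
\la t_2\norm{P_J^*G}^2\qquad\text{and}\qquad\la\Theta_2\Bigl(\frac k{N\eta_2}\Bigr)^2.
\]
Both are $\la t_2k/(N\eta_2^2)$. The variances of $\hat G_e$ are $\la t_2\Theta_2$. This gives \eqref{conc2}.
\end{proof}

\section{Gaussian component -- proof of Proposition \ref{p:gauss}}\label{sec:gauss}

Let $\Sym(D)$ be the space of real symmetric $D\times D$ matrices with the scalar product $\ip XY=\Tr XY$. For a given graph, let $\Phi_j$ be the matrix whose columns are the orthonormal eigenvectors with $|\lambda-E|\le\eta_j$. We list the columns of $\Phi_1$ first in $\Phi_2$. For a non-edge $e$ with $\norm{G_{ee}(z_2)}\lesssim1$ define
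\begin{equation}\label{Ae}
A_e:=\Phi_2^*P_e\bigl(\Delta^{-1}+\re G_{ee}(z_2)\bigr)^{-1}P_e^*\Phi_2\in\Sym(\cN_E(\eta_2)).
\end{equation}
This matrix describes the leading effect of adding $e$.

\subsection{Nondegeneracy -- proof of Proposition \ref{p:gauss}(i)}

\begin{lemma}\label{l:ball}
Suppose that $W$ is admissible. For every symmetric $X$ with $\norm X_2=1$, at least $N^2/d^{15}$ non-edges $e\subset\cU$ satisfy $|\ip X{A_e}|\ge N^{-1-3\delta}$.
\end{lemma}

\begin{proof}
Let $\gamma_u:=\re G_{uu}(z_2)$. For $u\in\cU$ this is negative and of order one. Let $\epsilon:=N^{-1/2-\delta}$. We claim that for every unit vector $\psi$ in the range of $\Phi_2$ and every $a\in\R$,
\begin{equation}\label{spread}
\bigl|\{u\in\cU:|\psi(u)/\gamma_u-a|>\epsilon\}\bigr|\ge N/d^7.
\end{equation}
Otherwise $\psi(u)=a\gamma_u+O(\epsilon)$ outside a set $S\supset\cU^c$ with $|S|\le N/d^6$. Since $\norm{(H-E)\psi}\le\eta_2$, there is a vertex $w\notin S\cup\cL$ that has no neighbour in $S$ and satisfies $|((H-E)\psi)(w)|\le\epsilon$. All $\gamma_u$ with $u\notin S$ have the same sign, so this equation gives $|a|\sqrt d\lesssim|a|+\epsilon\sqrt d$. Thus $|a|\lesssim\epsilon$ and $\norm{1_{S^c}\psi}\lesssim N^{-\delta}$. This contradicts Lemma \ref{l:uc}.

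Let $\phi_u$ be row $u$ of $\Phi_2$, written as a column, and let $\chi_u:=\phi_u/\gamma_u$. Take $u,u',v,v'$ independent and uniform in $\cU$, and put $\xi:=\chi_u-\chi_{u'}$ and $\xi':=\chi_v-\chi_{v'}$. By \eqref{spread}, $\P(|\ip\xi w|>\epsilon)\ge d^{-7}$ for each unit vector $w$.

Let $x_i,w_i$ be the eigenvalues and eigenvectors of $X$. The variable $\sum_ix_i^2\,1_{|\ip\xi{w_i}|>\epsilon}$ lies in $[0,1]$ and has mean at least $d^{-7}$. So $\norm{X\xi}\ge\epsilon d^{-4}$ with probability at least $d^{-7}/2$. Applying \eqref{spread} to $\xi'$ gives
\begin{equation}\label{four}
\P\bigl(|\ip{X\xi}{\xi'}|\ge\epsilon^2d^{-4}\bigr)\ge d^{-14}/2.
\end{equation}

Let $\tilde A_{uv}$ be \eqref{Ae} with $\re G_{ee}$ replaced by $\mathrm{diag}(\gamma_u,\gamma_v)$. Inverting the $2\times2$ matrix gives
\[
f(u,v):=\frac{d-\gamma_u\gamma_v}{\gamma_u\gamma_v}\ip X{\tilde A_{uv}}=2\sqrt d\,\ip{\chi_u}{X\chi_v}-\ip{\chi_u}{X\phi_u}-\ip{\chi_v}{X\phi_v}.
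\]
Thus $f(u,v)-f(u',v)-f(u,v')+f(u',v')=2\sqrt d\,\ip{X\xi}{\xi'}$. By \eqref{four}, $|\ip X{\tilde A_{uv}}|\ge2N^{-1-3\delta}$ with probability at least $d^{-14}/8$.

Finally, we have $\Tr|G(z_2)|^2\la n^2/D_2$ and $\cN_E(\eta_2)\le N^{2\delta}D_2$. So all but a fraction $O(N^{-\delta})$ of the pairs are non-edges with $|G_{uv}|\le N^{-\omega/2}$ and $\norm{\phi_u}^2+\norm{\phi_v}^2\le N^{3\delta}D_2/N$. For these pairs $\norm{A_e-\tilde A_{uv}}_2\le N^{-1-3\delta}$.
\end{proof}

Take $\cF$ and $J$ from Lemma \ref{l:reveal}. Let $\cG\subset\{0,1\}^J$ be the set of configurations that satisfy the conclusions of Lemmas \ref{l:reveal}(ii) and \ref{l:conc}. Let $\Xi\in\cF$ be the event that $\P(\sigma\notin\cG|\cF)\le N^{-100}$ and that there is a $\sigma^0\in\cG$ whose graph satisfies \eqref{adm} and
\begin{equation}\label{cov}
\sum_{e\in J^0}\ip X{A_e}^2\ge N^{-7\delta}\tau\norm X_2^2\quad\text{for all symmetric }X,\qquad J^0:=\{e\in J:\sigma^0_e=0\}.
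\end{equation}

\begin{proof}[Proof of Proposition \ref{p:gauss}(i)]
We show that the true configuration usually qualifies as $\sigma^0$. Condition on a graph for which $W$ is admissible. Take an $N^{-3}$-net of the unit sphere of $\Sym(\cN_E(\eta_2))$ with at most $\exp(N^{5\delta}D_2^2)$ points. Since $k\ge N^{2\omega}$, Chernoff's inequality shows that w.o.p., for each $X$ in the net, at least $k/(2d^{15})$ of the pairs from Lemma \ref{l:ball} are sites.

By Lemma \ref{l:most}(ii), with conditional probability $1-o(1)$ at most $kN^{-\delta}$ sites fail to be $1$-tame at every $h_l$. If the event of Lemma \ref{l:reveal}(iii) also holds, then for each $X$ in the net at least $k/(4d^{15})$ of these pairs lie in $J$. As $\norm{A_e}_2\lesssim1$, this gives \eqref{cov}. The events that we have discarded, apart from that of Lemma \ref{l:most}(ii), have total probability $O(N^{-12})$.
\end{proof}

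\subsection{The Schur complement}

From now on we condition on $\cF$, assume $\Xi$, and fix $\sigma^0$. The matrices $\Phi_1,\Phi_2,A_e$, as well as $H^0$ and $G^0$, refer to $\sigma^0$ and are deterministic. Let $D$ be the number of columns of $\Phi_1$. It lies in the required range by \eqref{adm}.

Let $R(z)$ be the resolvent of the compression of $H=H(\sigma)$ to the orthogonal complement of the range of $\Phi_1$, extended by zero. Put
\[
Z(z):=\Phi_1-R(z)H\Phi_1,\qquad M(z):=\Phi_1^*(H-z)Z(z).
\]
Then $(H-z)Z=\Phi_1M$ and $\Phi_1^*Z=1$. For non-real $z$,
\begin{equation}\label{schur}
M=(\Phi_1^*G\Phi_1)^{-1},\qquad Z=G\Phi_1M,\qquad R=G-G\Phi_1M\Phi_1^*G.
\end{equation}

Let $\sigma\in\cG$. By \eqref{conc1}, $\norm{G(z_1)-G^0(z_1)}\la t_1^{1/2}/\eta_1$, which already implies $\cN_E(2\eta_1)\ge1$. At $\sigma^0$ we have $\norm{M(z_1)}\le\sqrt2\eta_1$, $Z(z_1)=\Phi_1$ and $\norm{R(z_1)}\le1/(\sqrt2\eta_1)$. By \eqref{schur}, at $\sigma$ we therefore have
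\[
\norm{M(z_1)}\lesssim\eta_1,\qquad\norm{Z(z_1)-\Phi_1}\la t_1^{1/2},\qquad\norm{R(z_1)}\le\frac{1+o(1)}{\sqrt2\,\eta_1}.
\]
So the compression has no spectrum within $\frac34\eta_1$ of $E$. For real $x$ with $|x-E|\le\eta_1/2$ we have $Z(x)=Z(z_1)+(x-z_1)R(x)Z(z_1)$ and $R(x)\Phi_1=0$. Hence
\begin{equation}\label{Zx}
\norm{Z(x)-\Phi_1}\la t_1^{1/2},\qquad\norm{M(x)}\lesssim\eta_1.
\end{equation}
From now on $R,Z,M$ are evaluated at $E$, and we set $M:=0$ for $\sigma\notin\cG$. By Lemma \ref{l:schur} and $\tl\,t_1=N^{-3\alpha/4}/D_1$,
\begin{equation}\label{match}
\text{the spectra of $(H-E)/\eta_1$ and $M/\eta_1$ are $\tfrac12\epsilon_*$-close on $[-4\tl,4\tl]$.}
\end{equation}

\begin{lemma}[Derivatives of $M$]\label{l:der}
Suppose that $\sigma$ and all configurations that differ from it in one coin lie in $\cG$. Let $Y:=\Phi_2^*Z$. Then
\[
\max_{e\in J}\norm{\partial_eM}_2\la\frac{D_1}N,\qquad\sum_{e\in J^0}\norm{\partial_eM-Y^*A_eY}_2^2\la\frac{\tau D_1^3}{D_2}.
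\]
\end{lemma}

\begin{proof}
Write $Z_e:=P_e^*Z$. The resolvent identity gives
\begin{equation}\label{dM}
\partial_eM=(Z^{[e]}_e)^*\bigl(\Delta^{-1}+R^{[e]}_{ee}\bigr)^{-1}Z^{[e]}_e,\qquad Z^{[e]}_e=(1+\sigma_eR^{[e]}_{ee}\Delta)Z_e.
\end{equation}
By \eqref{schur} and tameness, $\norm{R_{ee}-G_{ee}(z_1)}\lesssim\eta_1\Theta_1$. Also $\norm{G_{ee}(z_1)-G_{ee}(z_2)}\lesssim\eta_2(\Theta_1\Theta_2)^{1/2}$. Both bounds are $\la(n/N)(D_2/D_1)^{1/2}\le t_2$. With \eqref{conc1} we obtain
\begin{equation}\label{Ree}
\norm{R^{[e]}_{ee}-g_e}\la t_2,\qquad\norm{R^{[e]}_{ee}-\re G^0_{ee}(z_2)}\la t_2\quad(e\in J^0).
\end{equation}
Since $Z=G(z_1)(H-z_1)Z$ and $\norm{(H-z_1)Z}\lesssim\eta_1$, we have $\norm{Z_e}_2^2\la D_1/N$. This proves the first claim.

For the second claim we compare $Z_e^{[e]}$ with $P_e^*\Phi_2Y$. Let $G,G^0$ be evaluated at $z_2$, and put
\[
\epsilon:=(D_1/D_2)^{1/2},\qquad h:=(H-z_2)Z=\Phi_1M-\ii\eta_2Z.
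\]
Note that $t_2\le\epsilon^2=\eta_1/\eta_2$ and $\norm h\lesssim\eta_2$. We have $S_eZ_e=\hat G_e(\sigma)h$, and $\hat G_e(\sigma^0)=P_e^*G^0$ for $e\in J^0$. Hence
\begin{equation}\label{three}
Z^{[e]}_e-P_e^*\Phi_2Y=\bigl(Z^{[e]}_e-S_eZ_e\bigr)+\bigl(\hat G_e(\sigma)-\hat G_e(\sigma^0)\bigr)h+P_e^*G^0h',
\end{equation}
where
\[
h':=h-(H^0-z_2)\Phi_2Y=\Phi_1M-\ii\eta_2(Z-\Phi_2Y)-(H^0-E)\Phi_2Y.
\]
By \eqref{conc1},
\[
(H^0-E)G^0Z=(1+\ii\eta_2G^0)Z=G\Phi_1M+\ii\eta_2(G^0-G)Z
\]
has norm $\la\epsilon$. The spectral theorem for $H^0$ then gives $\norm{Z-\Phi_2Y}\la\epsilon$ and $\norm{(H^0-E)\Phi_2Y}\la\eta_2\epsilon$. Thus $\norm{h'}\la\eta_2\epsilon$.

We bound the three terms in \eqref{three} by \eqref{Ree}, by \eqref{conc2}, and by \eqref{samp} and tameness, respectively. The matrices $h,h'$ have $D\la D_1$ columns, and $\Theta_2\eta_2^2\epsilon^2\la D_1/N$. We get
\[
\max_{e\in J^0}\norm{Z^{[e]}_e-P_e^*\Phi_2Y}_2^2\la\frac{D_1}N,\qquad\sum_{e\in J^0}\norm{Z^{[e]}_e-P_e^*\Phi_2Y}_2^2\la\frac kND_1\epsilon^2.
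\]
Comparing \eqref{dM} with \eqref{Ae} and using \eqref{Ree}, the sum in the lemma is
\[
\la\frac{D_1}N\cdot\frac kND_1\epsilon^2+k\,t_2^2\,\frac{D_1^2}{N^2}\la\frac{\tau D_1^3}{D_2}.\qedhere
\]
\end{proof}

\subsection{Integration by parts -- proof of Proposition \ref{p:gauss}(ii)}

Define $\cC X:=\sum_{e\in J^0}\ip{A_e}XA_e$. By \eqref{cov}, $\cC\ge N^{-7\delta}\tau$. Let $\Pi$ map a symmetric matrix to its upper left $D\times D$ block, and define the deterministic matrices
\[
B_e:=\Pi\,\cC^{-1}A_e\in\Sym(D)\qquad(e\in J^0).
\]
We write $B\otimes B'$ for the operator $X\mapsto\ip{B'}XB$ on $\Sym(D)$. Then
\[
\mathcal Q:=\sum_eB_e\otimes B_e=\Pi\,\cC^{-1}\Pi^*\le N^{7\delta}/\tau.
\]
Tameness at $\sigma^0$ gives $\norm{A_e}_2\la D_2/N$, so that $\tau\norm{B_e}_2\la D_2/N$.

The upper $D\times D$ block of $Y$ is $\Phi_1^*Z=1$. Therefore, \emph{whatever the value of $Y$},
\[
\sum_e\ip{Y^*A_eY}XB_e=\Pi(YXY^*)=X\qquad\text{for all }X\in\Sym(D).
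\]
With Lemma \ref{l:der} we conclude that, with probability $1-O(N^{-98})$,
\begin{equation}\label{stein}
\Bigl\lVert\sum_eB_e\otimes\partial_eM-\mathrm{Id}\Bigr\rVert_2\la(D_1^3/D_2)^{1/2}.
\end{equation}

Put $\tau':=N^{-8\delta}\tau$ and $L:=4\tau'\sum_e(\sigma_e-\frac12)B_e$. For $s\in[0,1]$ let $K_s$ be a centred Gaussian element of $\Sym(D)$, independent of $\sigma$, with covariance
\[
\Sigma_s:=2s\tau'\,\mathrm{Id}-4s^2\tau'^2\mathcal Q.
\]
This covariance increases with $s$, and $\Sigma_1\ge\tau'\,\mathrm{Id}$. We interpolate by $X_s:=M-sL+K_s$.

Let $\Psi\colon\Sym(D)\to[0,1]$ be smooth, with $\norm{\nabla^j\Psi}_2\la(D_1^5/\eta_1)^j$ for $j\le3$. For any function $\varphi$ of the coins, $\E[(\sigma_e-\frac12)\varphi]=\frac14\E\,\partial_e\varphi$. Moreover $\partial_eX_s=\partial_eM-4s\tau'B_e$. A Taylor expansion gives
\begin{align*}
\frac{\mathrm d}{\mathrm ds}\E\Psi(X_s)&=-\E\ip{\nabla\Psi(X_s)}L+\tfrac12\E\ip{\nabla^2\Psi(X_s)}{\Sigma_s'}\\
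&=\tau'\,\E\Bigl\langle\nabla^2\Psi(X_s),\,\mathrm{Id}-\sum_eB_e\otimes\partial_eM\Bigr\rangle+\mathcal E,
\end{align*}
because the terms containing $\mathcal Q$ cancel. Since $\tau\le\eta_1^2$ and $N\eta_1\ge N^\omega$, the remainder satisfies
\[
|\mathcal E|\la k\Bigl(\frac{D_2}N\Bigr)^3\Bigl(\frac{D_1^5}{\eta_1}\Bigr)^3+N^{-50}\le D_1^{135}N^{-\omega}+N^{-50}.
\]
By \eqref{stein}, the main term is $\la D_1^{10}(D_1^3/D_2)^{1/2}$. Hence $|\E\Psi(M)-\E\Psi(X_1)|\le D_1^{-8}$.

Put $\epsilon:=\eta_1D_1^{-3}$, and let $\mathcal A\subset\Sym(D)$ be a Borel set. Mollify the indicator of its $\epsilon$-neighbourhood at scale $\epsilon/D$ in each of the at most $D^2$ coordinates. This gives a function $\Psi$ as above. So $\P(M\in\mathcal A)\le\P(\mathrm{dist}(X_1,\mathcal A)\le2\epsilon)+D_1^{-8}$. By Strassen's theorem \cite{Str}, $M$ can be coupled with a copy $\tilde X$ of $X_1$ so that $\norm{M-\tilde X}\le3\epsilon$ with probability $1-O(D_1^{-8})$.

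Since $\Sigma_1\ge\tau'\,\mathrm{Id}$, we may write $\tilde X/\eta_1=V+\sqrt t\,\Gamma$, where $\Gamma$ is a GOE matrix independent of $V$ and
\[
t=\frac{\tau'D}{2\eta_1^2}=N^{-\alpha+O(\delta)}.
\]
As $\norm\Gamma\lesssim1$ w.o.p., \eqref{Zx} gives $\norm V\lesssim1$ on the coupling event. Together with \eqref{match}, this proves Proposition \ref{p:gauss}(ii).\qed

\section{Deformed GOE -- proof of Proposition \ref{p:goe}}\label{sec:goe}

\subsection{Local density}

Let $\mu$ be the empirical spectral measure of $V$. Let $\fm_s$ be the Stieltjes transform of its free convolution with the semicircle law of variance $s$, so that
\[
\fm_s(z)=\int\frac{\mu(\mathrm dx)}{x-\zeta},\qquad\zeta=z+s\fm_s(z).
\]
We recall two bounds of Biane \cite{Bia}. Taking imaginary parts gives $s\int|x-\zeta|^{-2}\mathrm d\mu=s\im\fm_s/\im\zeta\le1$, and hence $|\fm_s|\le s^{-1/2}$. Next, $s\fm_s'=X/(1-X)$ with $X:=s\int(x-\zeta)^{-2}\mathrm d\mu$. Here $|X|\le1$ and
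\[
\re(1-X)\ge2s(\im\zeta)^2\int|x-\zeta|^{-4}\mathrm d\mu\ge2s(\im\fm_s)^2.
\]
So $(\im\fm_s)^3$ is Lipschitz on the upper half-plane, with constant $2s^{-2}$.

Put $r:=N^{-3\alpha}$, $t':=N^\alpha/D$ and $\varrho:=\pi^{-1}\im\fm_{t-t'}(\ii0)$. Since $\fm_t(z)=\fm_{t-t'}(z+t'\fm_t(z))$, we have
\begin{equation}\label{flat}
(\im\fm_s(z))^3=(\pi\varrho)^3+O(N^{-\alpha/2})\qquad\text{for }|z|\le5r,\ s\in\{t-t',t\}.
\end{equation}
We use Lemma \ref{l:hl} with $\xi$ so small that $D^{2\xi}\le N^\delta$.

Suppose that $\varrho\le N^{-6\delta}$. Let $y\ge3\tl$ be minimal with $Dy\im\fm_t(\ii y)\ge N^\delta$. By Lemma \ref{l:hl} at $\ii y$ and \eqref{flat}, w.o.p.\ the number of eigenvalues in $[-3\tl,3\tl]$ is $O(N^\delta+D\tl N^{-6\delta})=O(N^{\alpha/4-4\delta})$. This is case (a).

From now on suppose that $\varrho>N^{-6\delta}$, and put $\nu:=D\varrho$. Then $N^{-9\delta}D_1\le\nu\la N^{\alpha/2}D_1$. In particular $\epsilon_*\ll1/\nu$ and $\Lambda:=\nu\tl\ge N^{\alpha/5}$. Write
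\[
V+\sqrt t\,\Gamma=V'+\sqrt{t'}\,\Gamma'',\qquad V':=V+\sqrt{t-t'}\,\Gamma',
\]
with independent GOE matrices $\Gamma',\Gamma''$. By Lemma \ref{l:hl} and \eqref{flat}, the Stieltjes transforms of both $V'$ and $V+\sqrt t\,\Gamma$ have imaginary part $(1+o(1))\pi\varrho$ at $x+\ii N^\delta/\nu$, for $|x|\le4r$. Integrating over $x$ shows that w.o.p., for both matrices,
\begin{equation}\label{reg}
\text{every interval $I'\subset[-2r,2r]$ with $|I'|\ge\ell_0:=N^{2\delta}/\nu$ contains $(1+o(1))\nu|I'|$ eigenvalues.}
\end{equation}
This gives the first assertion of case (b).

\subsection{Convergence at a fixed energy}

Lemma \ref{l:lsy} requires regularity on all scales up to order one, so we pass to a block. Condition on $V'$ satisfying \eqref{reg} and work in its eigenbasis. Split the indices according to whether the eigenvalue lies in $[-r,r]$:
\[
V'+\sqrt{t'}\,\Gamma''=\begin{pmatrix}V_{\mathrm{in}}+\Gamma_{\mathrm{in}}&B\\B^*&O\end{pmatrix}.
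\]
The diagonal matrix $V_{\mathrm{in}}$ has size $D'=(2+o(1))\nu r$, and $\Gamma_{\mathrm{in}},B,O$ are independent. W.o.p.\ $\norm{\sqrt{t'}\,\Gamma''}\lesssim\sqrt{t'}\ll r$, so that $\norm{(O-x)^{-1}}\le4/r$ for $|x|\le r/2$. The Schur complement at $0$ is
\[
V''+\Gamma_{\mathrm{in}},\qquad V'':=V_{\mathrm{in}}-BO^{-1}B^*.
\]
By Lemma \ref{l:schur}, its spectrum is $o(1/\nu)$-close to that of $V+\sqrt t\,\Gamma$ on $[-4\tl,4\tl]$, because $\tl\,t'/r^2\ll1/\nu$.

Write $BO^{-1}B^*=a+Q$ with the scalar $a:=(t'/D)\Tr O^{-1}$. Then $|a|\lesssim t'/r\ll r$. By the Hanson--Wright inequality, w.o.p.\ all entries of $Q$ are $\la t'/(r\sqrt D)$. For $|x|\le r$ let $K_x:=|V_{\mathrm{in}}-x|+\ell_0$. By \eqref{reg}, $\Tr K_x^{-1}\la\nu$. Hence
\[
\norm{K_x^{-1/2}QK_x^{-1/2}}\le\max_{i,j}|Q_{ij}|\,\Tr K_x^{-1}\la\frac{t'\nu}{r\sqrt D}\le N^{-\alpha}.
\]
So $V''+a$ lies between $V_{\mathrm{in}}\pm N^{-\alpha/2}K_x$. The maps $y\mapsto y\pm N^{-\alpha/2}(|y-x|+\ell_0)$ are increasing. Choosing $x$ to be the $i$th eigenvalue of $V_{\mathrm{in}}$, we see that the $i$th eigenvalue of $V''+a$ is $x+o(\ell_0)$.

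Thus the Stieltjes transform of $V''/r$ has imaginary part of order one at $x+\ii y$, for $|x|\le1/2$ and $g:=2\ell_0/r\le y\le10$. It equals $\pi/2+o(1)$ when $g\ll y\ll1$. The matrix $\Gamma_{\mathrm{in}}/r$ is $\sqrt T$ times a GOE matrix of size $D'$, where
\[
T:=\frac{t'D'}{Dr^2},\qquad N^{\alpha/2}g\le T\le\frac{N^{3\alpha}}{D'}.
\]
By the subordination equation, the density of the free convolution at time $T$ is $1/2+o(1)$ on $[-1/4,1/4]$. We apply Lemma \ref{l:lsy} with $\bar g=D'^{-1/10}\gg\tl/r$, conditionally on $V''$. Denoting the eigenvalues of $V+\sqrt t\,\Gamma$ by $\mu_i$, we obtain
\begin{equation}\label{sine}
\sum_i\delta_{\nu(\mu_i-x)}\longrightarrow\mathrm{Sine}_1\quad\text{in distribution, uniformly for }|x|\le3\tl.
\end{equation}

\subsection{Gap statistics}

Measure lengths in units of $1/\nu$, so that $[-\tl/2,\tl/2)$ has length $\Lambda$. Let $F'$ be a bounded continuous function of finitely many consecutive gaps, with Palm expectation $\bar F'$, and let $\epsilon>0$. The process $\mathrm{Sine}_1$ is ergodic. So for a large constant $L$, with probability at least $1-\epsilon$, it has $(1+O(\epsilon))L$ points in $[0,L)$ and the sum of $F'$ over them is $(\bar F'+O(\epsilon))L$.

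Cut our interval into blocks of length $L$. By \eqref{sine}, the expected fraction of blocks that violate these two estimates is at most $2\epsilon$. By \eqref{reg} the total number of points is $(1+o(1))\Lambda$. Hence the violating blocks contain $O(\epsilon\Lambda)$ points in expectation. It follows that the empirical law of consecutive gaps converges in probability to that of $(\varsigma_j)$.

By \eqref{reg}, no gap near the interval exceeds $N^{2\delta}$, and the empirical mean gap tends to $1=\E\varsigma_1$. The convergence therefore extends to continuous functions of linear growth. Apply it to $|m_0^{-1}(s_i+\dots+s_{i+m_0-1})-1|$, whose Palm expectation tends to $0$ as $m_0\to\infty$. Splitting $2m$ gaps into groups of $m_0$ shows that the empirical mean of $|\bar s_i-1|$ tends to $0$; boundary terms are negligible because $mN^{2\delta}\ll\Lambda$. So the average of $F_i$ tends to $\bar F$ in probability.

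Since $F$ is bounded and Lipschitz, this remains true when every point is moved by $\nu\epsilon_*=o(1)$. This proves case (b).\qed

\appendix
\section{Tools}\label{sec:tools}

\subsection{Concentration inequalities}

\begin{lemma}[Talagrand \cite{Tal}]\label{l:tal}
Let $\sigma$ be uniform on $\{0,1\}^J$ and let $\mathcal A\subset\{0,1\}^J$. Outside an event of probability at most $e^{-s^2/4}/\P(\mathcal A)$, there is a probability measure $\nu$ on $\mathcal A$, depending on $\sigma$, with $\sum_f\nu(\sigma'_f\ne\sigma_f)^2\le s^2$.
\end{lemma}

\begin{lemma}[Matrix Chernoff inequality \cite{Tro}]\label{l:chern}
Let $X_e$ be independent positive semidefinite $N\times N$ matrices with $\norm{X_e}\le R$. For $s\ge6\norm{\sum_e\E X_e}$ we have $\P(\norm{\sum_eX_e}\ge s)\le N2^{-s/R}$.
\end{lemma}

\begin{lemma}[Matrix Efron--Stein inequality]\label{l:es}
Let $\sigma$ be uniform on $\{0,1\}^J$ given $\cF$. Let $X(\sigma)$ be a matrix whose size and norm are at most $N^C$, and let $|J|\le N^2$ and $v\ge N^{-C}$. Suppose that w.o.p.\ the two variances $\norm{\sum_f(\partial_fX)^*\partial_fX}$ and $\norm{\sum_f\partial_fX(\partial_fX)^*}$ are at most $v^2$. Then w.o.p.\ $\norm{X-\E_\cF X}\le N^\delta v$.
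\end{lemma}

\begin{proof}
For Hermitian $X$ and any integer $j\ge1$, \cite[Theorem 4.2]{PMT} gives
\[
\E_\cF\Tr(X-\E_\cF X)^{2j}\le(4j)^j\,\E_\cF\Tr\Bigl(\sum_f(\partial_fX)^2\Bigr)^j.
\]
Apply this to the Hermitian dilation of $X$ with a large constant $j$, and use Markov's inequality.
\end{proof}

\subsection{Perturbation theory}

\begin{lemma}\label{l:schur}
Let $H$ be symmetric and $\Phi$ an isometry, and define $R,Z,M$ as in Section \ref{sec:gauss}. Suppose that for real $x$ with $|x-E|\le r$ the resolvent $R(x)$ exists and $\norm{Z(x)-\Phi}\le\epsilon$. Then for $r'\le r/4$ and $\epsilon\le1/2$, the spectra of $H-E$ and $M(E)$ are $2\epsilon^2r'$-close on $[-r',r']$.
\end{lemma}

\begin{proof}
The eigenvalues of $H$ in this range are, with multiplicity, the zeros of the ordered eigenvalues of $M(x)$. We have $M'(x)=-Z^*Z=-1-(Z-\Phi)^*(Z-\Phi)$. So each of these functions has slope in $[-1-\epsilon^2,-1]$.
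\end{proof}

\subsection{Dyson Brownian motion}

In the following two results $V$ is a deterministic symmetric $D\times D$ matrix, $\Gamma$ is a GOE matrix, and $\fm_s$ is defined as in Section \ref{sec:goe}.

\begin{lemma}[Huang--Landon {\cite[Theorem 3.1]{HL}}]\label{l:hl}
Fix $\xi>0$. Suppose that $\norm V\lesssim1$ and $D^{-1}\le s\le D^{-\xi}$. With probability $1-O(D^{-C})$ for every $C$,
\[
\Bigl|\frac1D\Tr(V+\sqrt s\,\Gamma-z)^{-1}-\fm_s(z)\Bigr|\le\frac{D^\xi}{D\im z}
\]
for all $z$ in the upper half-plane with $|z|\le1$ and $D\im z\,\im\fm_s(z)\ge D^{2\xi}$.
\end{lemma}

\begin{lemma}[Landon--Sosoe--Yau {\cite[Theorem 2.2]{LSY}}]\label{l:lsy}
Fix $\xi,C>0$. Let $D^{-1}\le g$, $\bar g\le D^{-\xi}$ and $D^\xi g\le T\le D^{-\xi}\bar g^2$. Suppose that $\norm V\le D^C$ and that $C^{-1}\le\im\fm_0(x+\ii y)\le C$ for $|x|\le\bar g$ and $g\le y\le10$. For $|x|\le\bar g/2$, centre the eigenvalues of $V+\sqrt T\,\Gamma$ at $x$ and multiply them by $D\im\fm_T(x+\ii0)/\pi$. As $D\to\infty$, the correlation functions of this point process converge vaguely to those of $\mathrm{Sine}_1$. In particular, the process converges in distribution.
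\end{lemma}

\end{document}
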